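\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\newcommand{\B}{\mathcal B}
\newcommand{\fH}{\mathfrak H}
\newcommand{\fK}{\mathfrak K}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\one}{\mathbf 1}
\newcommand{\bs}{\backslash}
\DeclareMathOperator{\dv}{div}

\title[Harmonic Functions and Superrigidity]{Harmonic Functions and Superrigidity of Actions on CAT(0) Cube Complexes of Arbitrary Dimension}
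\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a superrigidity theorem for actions on CAT(0) cube complexes of integrable irreducible lattices in products of locally compact groups. The complex may be infinite dimensional and the action is arbitrary. Up to a virtually abelian part, the action comes from continuous actions of the factors.

As a corollary, every action of an irreducible lattice in a higher rank connected semisimple Lie group on a CAT(0) cube complex has a fixed point. This proves a conjecture of Cornulier.

The proof associates to two ends of a Schreier graph of the lattice a non-constant harmonic function on the ambient group which is a sum of functions on the factors.
\end{abstract}

\maketitle

\section{Introduction}

This paper describes how an irreducible lattice in a product of locally compact groups can act on a CAT(0) cube complex, when nothing is assumed about the dimension of the complex or about the action.

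The established route to such results is to attach a non-zero cohomology class to the action and then to apply a splitting theorem for the cohomology of products. Shalom did this for trees, using reduced cohomology \cite{Sh}. For finite dimensional CAT(0) cube complexes, Chatterji, Fern\'os and Iozzi constructed the \emph{median class} in second bounded cohomology and proved that it does not vanish for non-elementary actions \cite[Theorem~1.1]{CFI}. With the splitting theorem of Burger--Monod \cite{BM} they deduced superrigidity \cite[Theorem~1.5]{CFI}. Together with Caprace's appendix, this gave a fixed point theorem for lattices in semisimple Lie groups \cite[Corollary~1.7]{CFI}. There are versions for median spaces of finite rank, due to Fioravanti \cite{Fi} and Ma--Messaci \cite{MM}. Monod's theorem \cite{Mo} allows infinite dimensional CAT(0) spaces, under hypotheses on the action.

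The non-vanishing theorem of \cite{CFI} is false in infinite dimension. The lamplighter group $\Z/2\wr\Z$ acts vertex transitively on the infinite cube with vertex set $\bigoplus_\Z\Z/2$. The visual boundary is empty and there is no finite orbit in the Roller compactification $\{0,1\}^\Z$. Yet the group is amenable, so its bounded cohomology with dual coefficients vanishes in positive degrees. We show, by a different method, that superrigidity does survive.

Throughout, $G=G_1\times\dots\times G_\ell$ is a product of $\ell\geq2$ locally compact second countable groups, with projections $p_i$. A lattice $\G<G$ is \emph{irreducible} if every $p_i(\G)$ is dense. It is \emph{integrable} if it is finitely generated and its induction cocycle has integrable word length (see \S\ref{sub:ind}). Cocompact lattices in compactly generated groups are integrable. So are the square-integrable lattices of \cite{Sh}, which include the irreducible lattices in higher rank semisimple groups over local fields.

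\begin{theorem}[Superrigidity]\label{thm:main}
Let $\G<G_1\times\dots\times G_\ell$ be an integrable irreducible lattice acting without inversions on a CAT(0) cube complex $X$, of finite or infinite dimension. Then $X$ contains a non-empty $\G$-invariant convex subcomplex that splits equivariantly as a product $X_0\times X_1\times\dots\times X_\ell$, and each $X_i$ contains a non-empty $\G$-invariant median subalgebra $M_i$, such that:
\begin{enumerate}
\item for $i\geq1$, the action on $M_i$ extends via $p_i$ to a continuous action of $G_i$;
\item the action on $M_0$ factors through a virtually abelian group.
\end{enumerate}
\end{theorem}

Inversions disappear after one cubical subdivision. If $X$ is irreducible and has no proper invariant convex subcomplex, the theorem says that $X=X_i$ for a single $i$. The factor $X_0$ is needed, as a lattice $\Z^2<\R\times\R$ shows. The passage to median subalgebras is needed already for square complexes \cite{Fi}.

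A group has \emph{Property FW} if each of its continuous actions on a CAT(0) cube complex has a fixed point. The following was conjectured by Cornulier \cite[Conjecture~1.9]{Co2}. It removes the dimension hypothesis from \cite[Corollary~1.7]{CFI}.

\begin{cor}\label{cor:Lie}
Every irreducible lattice in a connected semisimple Lie group of real rank at least $2$ without compact factors has Property FW.
\end{cor}

The centre may be infinite. Cornulier proved the statement when some simple factor has Property (T), and for certain non-uniform lattices such as $\mathrm{SL}_2(\Z[\sqrt2])$ \cite{Co1,Co2}. More recently, Zhao treated actions with solvable hyperplane stabilizers \cite{Zh}. Chatterji and Messaci showed that an action of an irreducible lattice in a product of rank one groups is Roller elementary or has no contracting isometry \cite{CM}. To our knowledge the conjecture was open for cocompact irreducible lattices in $\mathrm{SL}_2(\R)\times\mathrm{SL}_2(\R)$. These lattices act properly on median spaces of infinite rank \cite{CD}, so the corollary does not extend to all median spaces. For general ambient groups we obtain a criterion.

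\begin{cor}\label{cor:FW}
An integrable irreducible lattice $\G<G_1\times\dots\times G_\ell$ has Property FW if and only if every $G_i$ has Property FW and no finite index subgroup of $\G$ maps onto $\Z$.
\end{cor}

Behind these results is a description of the possible hyperplane stabilizers. For $U\subset G_i$, write $\G_U:=\G\cap p_i^{-1}(U)$.

\begin{theorem}\label{thm:ends}
Let $\G<G_1\times\dots\times G_\ell$ be an integrable irreducible lattice and let $H<\G$ be a subgroup whose Schreier graph has more than one end. Then $H$ is commensurable either with $\G_U$, for an open subgroup $U$ of some $G_i$, or with the kernel of an epimorphism from a finite index subgroup of $\G$ onto $\Z$.
\end{theorem}

In one respect Theorem~\ref{thm:main} does not supersede \cite{CFI}: for non-elementary actions in finite dimension, that paper needs no integrability. For arbitrary actions some finiteness hypothesis is necessary, since Theorem~\ref{thm:main} fails for a cocompact lattice that is not finitely generated (Example~\ref{ex}). We do not know whether it holds for all finitely generated irreducible lattices.

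The proof of Theorem~\ref{thm:ends} runs a current through $H\bs G$, from $n$ points near one end to $n$ points near another. As $n\to\infty$ the divergence of the current tends to zero in $L^2$. A Bochner identity then forces the limiting potential to be a sum of functions on the factors. We use a nonlinear Ohm law with bounded currents, so that the flux cannot escape through the cusps of a non-uniform lattice.

Studying ends by means of harmonic functions and a Bochner formula is a classical strategy in Riemannian and K\"ahler geometry; see Li--Tam \cite{LT}, Napier--Ramachandran \cite{NR} and Delzant--Gromov \cite{DG}. Cornulier observed in \cite{Co2} that \cite{NR} bounds the number of ends by two in the Hermitian case. The linear form of our Bochner identity is closely related to Shalom's splitting theorem \cite{Sh}. The passage to vertices fixed by some $\G_U$ follows \cite{Sh,CFI,Co2}.

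Section~\ref{sec:prelim} fixes notation and collects basic facts. The harmonic function is constructed in \S\ref{sec:harm} and is used in \S\ref{sec:ends} to prove Theorem~\ref{thm:ends}. Theorem~\ref{thm:main} is proved in \S\ref{sec:proof}, and the corollaries in \S\ref{sec:appl}.

\section{Preliminaries and Basic Results}\label{sec:prelim}

\subsection{CAT(0) Cube Complexes}
We identify a CAT(0) cube complex $X$ with its vertex set, endowed with the combinatorial metric $d$. A \emph{median subalgebra} is a subset closed under taking medians. Let $\fH$ be the set of halfspaces and $\fh\mapsto\fh^*$ the complementation. Set $\sigma_v:=\{\fh\in\fH:v\in\fh\}$, so that $|\sigma_v\triangle\sigma_w|=2d(v,w)$. An action is \emph{without inversions} if no element maps a halfspace to its complement. Two standard facts hold in every dimension.
\begin{itemize}
\item[(C1)] If $\fK=\fK^*\subset\fH$, the sets $\sigma_v\cap\fK$ are the vertices of a CAT(0) cube complex $X(\fK)$ with set of halfspaces $\fK$. If $\fH$ is partitioned into pairwise transverse sets $\fK_i=\fK_i^*$, then $X=\prod_iX(\fK_i)$. See \cite{Ro} and \cite[\S2]{CS}.
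\item[(C2)] A group with a bounded orbit stabilizes a cube \cite{Ge}, \cite[\S7.G]{Co1}. If it acts without inversions, it preserves a co-orientation of the hyperplanes, and hence fixes a vertex of that cube.
\end{itemize}

\subsection{Schreier Graphs and Their Ends}
Let $\G$ be generated by a finite symmetric set $S$, with word length $|\cdot|$. The Schreier graph of $H<\G$ is $\Sigma:=H\bs\G$, with edges $\{x,xs\}$ for $s\in S$ and base point $o=H$. Two subsets are \emph{commensurate} if their symmetric difference is finite. A subset $A\subset\Sigma$ is \emph{commensurated} if it is commensurate to all its translates, and then $|A\triangle A\g|\leq C|\g|$ for some $C$. A \emph{cut} is a commensurated subset that is infinite and has infinite complement. Cuts exist exactly when $\Sigma$ has more than one end.

Any two distinct ends are joined by a \emph{line}, that is, an injective path $(x_k)_{k\in\Z}$. A function on $\Sigma$ whose differences along edges are summable extends continuously to the end compactification.

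A locally compact group has Property FW if and only if, in each of its continuous actions on a discrete set, every commensurated subset is commensurate to an invariant one. For a finitely generated group this means that no Schreier graph has more than one end. Property FW passes to quotients and to subgroups of finite index. See \cite{Co1,Co2}.

\subsection{Integrable Lattices and Induction}\label{sub:ind}
Let $\G<G$ be a finitely generated irreducible lattice. The groups $G_i$ are unimodular, and we put $G_i':=\prod_{j\neq i}G_j$. Let $\F$ be a Borel set with $G=\bigsqcup_{\g\in\G}\g\F$, and define $\alpha(\omega,g)\in\G$ by $\omega g\in\alpha(\omega,g)\F$. We call $\G$ \emph{integrable} if $\F$ can be chosen so that
\[
\lambda(g):=\int_\F|\alpha(\omega,g)|\,d\omega<\infty\qquad\text{for all }g\in G.
\]
We assume this until the end of \S\ref{sec:proof}. Fix a compact set $V\subset\F$ of Haar measure $|V|>0$.

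A \emph{box} is a product of open subsets of the factors. Fix a symmetric relatively compact box $B_0=\prod_iB_{0,i}$ containing $S\cup V\cup\{e\}$. By density, $B_{0,i}$ generates $G_i$. Let $\|g\|$ be the least $n\geq1$ with $g\in B_0^n$. The function $\lambda$ is measurable and subadditive, hence locally bounded by Steinhaus' theorem. Thus $\lambda(g)\leq C\|g\|$. Here and below $C$ denotes a constant that may change from line to line. Fix symmetric probability measures $\mu_i$ on $G_i$, with continuous and everywhere positive densities, such that $\int\|g\|\,d\mu_i(g)<\infty$.

For $H<\G$, let $Y:=H\bs G=\bigsqcup_{x\in\Sigma}x\F$, with its right $G$-invariant measure. We regard functions on $Y$ also as left $H$-invariant functions on $G$. Let $E_i:=Y\times G_i$, with the measure $\frac12\,dy\,d\mu_i(g)$, which is preserved by the \emph{flip} $(y,g)\mapsto(yg,g^{-1})$. Let $E:=\bigsqcup_iE_i$, and let $E(W)$ be the part of $E$ lying over $W\subset Y$. For a function $u$ on $Y$ put
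\[
du(y,g):=u(yg)-u(y),\qquad d_iu:=du|_{E_i},\qquad Ju(x):=\frac1{|V|}\int_Vu(xv)\,dv\quad(x\in\Sigma).
\]

For every relatively compact box $B$ there is a constant $C_B$ such that, for all $\Sigma'\subset\Sigma$, $q\in\{1,2\}$ and measurable $u$,
\begin{equation}\label{eq:poincare}
\sum_{x\in\Sigma'}\int_{B\times B}|u(xb)-u(xb')|^q\,db\,db'\leq C_B\int_{E(\Sigma'B)}|du|^q .
\end{equation}
To see this, pass from $b$ to $b'$ one coordinate at a time. The density of $\mu_i$ is bounded below on $p_i(B^{-1}B)$, and a point of $Y$ equals $xb$ for at most $|\G\cap BB^{-1}|$ pairs $(x,b)\in\Sigma\times B$. Taking $B=B_0^2$ gives a constant $C_0$ with
\begin{equation}\label{eq:J}
\sum_{x\in\Sigma'}\sum_{s\in S}|Ju(xs)-Ju(x)|\leq C_0\int_{E(\Sigma'B_0^2)}|du| .
\end{equation}

Let $\B$ be the algebra of bounded measurable functions $u$ on $Y$ with $du\in L^1(E)$. By \eqref{eq:J}, for $u\in\B$ the function $Ju$ extends continuously to the ends of $\Sigma$. If $A\subset\Sigma$ is commensurated and $a:=\one_{A\F}$, then $Ja=\one_A$ and
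\begin{equation}\label{eq:a}
\int_Y|a(yg)-a(y)|\,dy=\int_\F|A\triangle A\,\alpha(\omega,g)^{-1}|\,d\omega\leq C\|g\| .
\end{equation}
In particular $a\in\B$. This is the only use of integrability.

\subsection{A Nonlinear Laplacian}
Let $\psi:=\tanh$ and
\[
D_if(y):=\int_{G_i}\psi\big(f(y)-f(yg)\big)\,d\mu_i(g).
\]
For a function $\vartheta$ on $E_i$ that changes sign under the flip, put $\dv_i\vartheta(y):=-\int\vartheta(y,g)\,d\mu_i(g)$. Thus $D_if=\dv_i\psi(d_if)$. Applying the flip gives
\begin{equation}\label{eq:green}
\int_{E_i}\vartheta\,d_iu=\int_Yu\,\dv_i\vartheta ,
\end{equation}
provided $\vartheta$ is bounded and $u\in L^1$, or both are in $L^2$. These definitions and \eqref{eq:green} make sense for any measure preserving right action of $G_i$.

\begin{lemma}\label{lem:liouville}
Suppose that $G_i$ acts on a space preserving a finite measure, and that $f$ is a real measurable function with $D_if\leq0$. Then $d_if=0$ almost everywhere.
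\end{lemma}

\begin{proof}
By \eqref{eq:green} with $u=1$, we have $D_if=0$ almost everywhere. With $u=\psi(f)$ we then get $\int\psi(d_if)\,d_i\psi(f)=0$. The integrand is positive wherever $d_if\neq0$.
\end{proof}

\section{Construction of the Harmonic Function}\label{sec:harm}

\begin{prop}\label{prop:harm}
Let $(x_k)_{k\in\Z}$ be a line in $\Sigma=H\bs\G$, going from an end $\xi^-$ to an end $\xi^+$. There are $\kappa>0$ and continuous functions $f_i:G_i\to\R$ such that $f:=\sum_if_i\circ p_i$ is left $H$-invariant and has the following properties.
\begin{enumerate}
\item $|f(yg)-f(y)|\leq C\|g\|$ for all $y,g\in G$.
\item $D_if=0$ for all $i$.
\item The functions $e_i(y):=\int\psi(d_if(y,g))^2\,d\mu_i(g)$ satisfy
\[
\sup_{s\in\R}\int_{\{y\in Y:\,|f(y)-s|\leq1\}}e_i<\infty .
\]
\item $\int_E\psi(df)\,du=\kappa\big(Ju(\xi^+)-Ju(\xi^-)\big)$ for all $u\in\B$.
\end{enumerate}
\end{prop}

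Note that $e_i$ is continuous and $H$-invariant and depends only on $p_i(y)$. It is everywhere positive unless $f_i$ is constant. The proof of the proposition occupies this section.

\subsection{Approximate Solutions}
Let $0<\kappa\leq1/C_0$; it will be chosen in Lemma~\ref{lem:thick}. Put
\[
\rho_n:=\frac{\kappa}{n|V|}\sum_{k=1}^n\big(\one_{x_kV}-\one_{x_{-k}V}\big),\qquad\text{so that}\qquad\|\rho_n\|_2^2=\frac{2\kappa^2}{n|V|}\longrightarrow0 .
\]
The set $E^n:=E(\{x_{-n},\dots,x_n\}B_0^2)$ has finite measure, and \eqref{eq:J} gives $|\int_Y\rho_nu|\leq\int_{E^n}|du|$.

Let $\mathcal D$ be the space of measurable functions $u$ on $Y$ with $du\in L^2(E)$, modulo constants. By \eqref{eq:poincare}, it is a Hilbert space for the norm $\|du\|_2$. Let $\delta_n:=1/(n|E^n|)$. The functional
\[
u\longmapsto\int_E\Big(\log\cosh(du)+\frac{\delta_n}2|du|^2\Big)-\int_Y\rho_nu
\]
is continuous, convex and coercive on $\mathcal D$. It therefore has a minimizer $F_n$, at which its value is at most $0$. Since $\log\cosh t\geq\max(0,|t|-1)$, we obtain $\frac{\delta_n}2\|dF_n\|_2^2\leq|E^n|$, that is,
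\begin{equation}\label{eq:small}
\|\delta_n\,dF_n\|_2^2\leq2/n .
\end{equation}
With $\vartheta_n:=\psi(dF_n)+\delta_n\,dF_n\in L^2(E)$, the Euler--Lagrange equation reads
\begin{equation}\label{eq:EL}
\int_E\vartheta_n\,du=\int_Y\rho_nu\qquad(u\in\mathcal D).
\end{equation}
Let $\varphi:\R\to\R$ be bounded, non-decreasing and $1$-Lipschitz. The positive and negative parts of $\rho_n$ each have mass $\kappa$, so the choice $u=\varphi(F_n)$ gives
\begin{equation}\label{eq:level}
\int_E\psi(dF_n)\,d\varphi(F_n)\leq\kappa\,(\sup\varphi-\inf\varphi).
\end{equation}
The integrand here is non-negative.

\subsection{The Bochner Identity}
For $i\neq j$ and $(y,g,k)\in Y\times G_i\times G_j$, put
\begin{gather*}
s_n:=dF_n(y,g),\qquad t_n:=dF_n(y,k),\\
r_n:=F_n(ygk)-F_n(yg)-F_n(yk)+F_n(y),\\
Q^{ij}_n:=\big(\psi(s_n+r_n)-\psi(s_n)\big)\big(\psi(t_n+r_n)-\psi(t_n)\big)\geq0 .
\end{gather*}

\begin{lemma}\label{lem:bochner}
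We have $D_iF_n\to0$ in $L^2(Y)$ and $Q_n^{ij}\to0$ in $L^1(Y\times G_i\times G_j,\,dy\,d\mu_i\,d\mu_j)$.
\end{lemma}

\begin{proof}
Write $\vartheta=\vartheta_n$. We claim that
\[
\iiint\big(\vartheta(yk,g)-\vartheta(y,g)\big)\big(\vartheta(yg,k)-\vartheta(y,k)\big)\,dy\,d\mu_i(g)\,d\mu_j(k)
=4\int_Y\dv_i\vartheta\,\dv_j\vartheta .
\]
Expand the product into four integrable terms. Since $g$ and $k$ commute, the substitutions $(y,g)\mapsto(yg,g^{-1})$ and $(y,k)\mapsto(yk,k^{-1})$ turn each term, with its sign, into the integral of $\vartheta(y,g)\vartheta(y,k)$. This proves the claim.

The two factors on the left are $\psi(s_n+r_n)-\psi(s_n)+\delta_nr_n$ and $\psi(t_n+r_n)-\psi(t_n)+\delta_nr_n$, so their product is at least $Q_n^{ij}$. By \eqref{eq:green} and \eqref{eq:EL} we have $\sum_i\dv_i\vartheta_n=\rho_n$. Hence
\[
\sum_i\|\dv_i\vartheta_n\|_2^2+\frac14\sum_{i\neq j}\|Q_n^{ij}\|_1\leq\|\rho_n\|_2^2\longrightarrow0 .
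\]
Finally, $\dv_i\vartheta_n-D_iF_n\to0$ in $L^2$ by \eqref{eq:small}.
\end{proof}

We pass to a subsequence along which the norms $\|D_iF_n\|_2$ and $\|Q^{ij}_n\|_1$ are summable. The convergences in the lemma then also hold almost everywhere.

\subsection{Local Boundedness}
We now work on $G$.

\begin{lemma}\label{lem:thick}
If $\kappa$ is small enough, there are numbers $m_n(\g)$, $\g\in\G$, such that for almost every $y\in\g B_0$ we have $|F_n(y)-m_n(\g)|\leq\ell+1$ for all large $n$.
\end{lemma}

\begin{proof}
Let $P_iu(y):=\int u(yg)\,d\mu_i(g)$. Put $P:=P_1\cdots P_\ell$ and $\mu:=\mu_1\times\dots\times\mu_\ell$. Choose a relatively compact box $B\supset B_0$ with $\mu\{g:B_0g\not\subset B\}\leq4^{-\ell-1}$. Let $m=m_n(\g)$ be a median of $F_n$ on $\g B$, and let $N_R:=\{y\in G:|F_n(y)-m|>R\}$.

For $\varphi(t):=\max(-1,\min(1,t-m))$ we have $|d\varphi(F_n)|\leq\min(2,|dF_n|)\leq3|\psi(dF_n)|$. So \eqref{eq:level} gives $\|d\varphi(F_n)\|_2^2\leq6\kappa$. Each of the inequalities $\varphi(F_n)\leq0$ and $\varphi(F_n)\geq0$ holds on at least half of $\g B$. Therefore \eqref{eq:poincare} gives $|N_1\cap\g B|\leq12\,C_B\kappa/|B|$. The density of $\mu$ is bounded on $B_0^{-1}B$. We can thus choose $\kappa$, independently of $n$ and $\g$, so that
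\[
P\one_{N_1}\leq\tfrac12\,4^{-\ell}\quad\text{on }\g B_0 .
\]

Since $\psi(1)>3/4$, at every point of $N_{R+1}$ we have $|D_iF_n|\geq\frac34-2P_i\one_{N_R}$. Hence
\[
\one_{N_{R+1}}\leq4P_i\one_{N_R}+4|D_iF_n| .
\]
Applying this with $R=i=1,\dots,\ell$, we obtain
\[
\one_{N_{\ell+1}}\leq4^\ell P\one_{N_1}+w_n,\qquad w_n:=\sum_i4^{\ell-i+1}P_\ell\cdots P_{i+1}|D_iF_n| .
\]
The norms $\|w_n\|_{L^2(Y)}$ are summable, so $w_n\to0$ almost everywhere. A point of $\g B_0$ at which $w_n<1/2$ does not lie in $N_{\ell+1}$.
\end{proof}

Fix such a $\kappa$, and normalize $F_n$ by $m_n(e)=0$. For $s\in S$ the open sets $\g B_0$ and $\g sB_0$ meet. It follows that $(m_n(\g))_n$ is bounded for each $\g$.

\begin{lemma}\label{lem:everywhere}
The sequence $(F_n(y))_n$ is bounded for almost every $y\in G$. Moreover $r_n\to0$ almost everywhere, for all $i\neq j$.
\end{lemma}

\begin{proof}
Let $O$ be the largest open subset of $G$ on which the sequence is almost everywhere bounded. It contains $\G B_0$. If $s_n$ and $t_n$ are bounded and $Q_n^{ij}\to0$, then $r_n\to0$. The second assertion therefore follows from the first. The same observation, applied to almost every triple near $(y,g,k)$, shows that
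\begin{equation}\label{eq:rect}
y,\ yg,\ yk\in O\ \Longrightarrow\ ygk\in O\qquad(g\in G_i,\ k\in G_j,\ i\neq j).
\end{equation}

Suppose that two boxes $B',B''\subset O$ have a common point $z$, and let $y\in\prod_i(p_iB'\cup p_iB'')$. For $I\subset\{1,\dots,\ell\}$, let $z^I$ have the coordinates of $y$ on $I$ and those of $z$ elsewhere. Then $z^I\in O$ if $|I|\leq1$. By \eqref{eq:rect} and induction on $|I|$, this holds for all $I$. Thus $O$ contains the box $\prod_i(p_iB'\cup p_iB'')$.

Enumerate $\G$ so that each box $\g B_0$ after the first meets an earlier one, and apply this repeatedly. We get $O\supset\prod_ip_i(\G)B_{0,i}=G$.
\end{proof}

\subsection{Passing to the Limit}
\begin{proof}[Proof of Proposition~\ref{prop:harm}]
By Lemma~\ref{lem:everywhere} and Fubini's theorem, there is $z\in G$ with the following properties:
\begin{itemize}
\item $(F_n(z))_n$ is bounded;
\item for each $i$ and almost every $g\in G_i$, the sequence $F_n(zg)$ is bounded and $D_iF_n(zg)\to0$;
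\item for almost every $(g_1,\dots,g_\ell)\in G$,
\begin{equation}\label{eq:additive}
F_n(zg_1\cdots g_\ell)-F_n(z)-\sum_i\big(F_n(zg_i)-F_n(z)\big)\longrightarrow0 .
\end{equation}
\end{itemize}
Fix $i$. The functions
\[
\Phi_n(t,g):=\int_{G_i}\psi\big(t-F_n(zk)\big)\,d(g\mu_i)(k)
\]
on $\R\times G_i$ are bounded and equicontinuous, because $g\mapsto g\mu_i$ is continuous in total variation. Along a subsequence they converge locally uniformly to some $\Phi$. Since $F_n(zk)$ is bounded for almost every $k$, Fatou's lemma shows that $\Phi(\cdot,g)$ is strictly increasing, with limits $\pm1$ at $\pm\infty$. So it has a unique zero, which depends continuously on $g$. Now $\Phi_n(F_n(zg),g)=D_iF_n(zg)\to0$. Hence $F_n(zg)$ converges to this zero for almost every $g\in G_i$.

By \eqref{eq:additive}, a subsequence of $(F_n)$ converges almost everywhere to a continuous function of the form $f=\sum_if_i\circ p_i$. It is $H$-invariant, and (2) follows by dominated convergence and continuity.

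Lemma~\ref{lem:thick} gives $|f(\g b)-f(\g)|\leq2\ell+2$ for $\g\in\G$ and $b\in B_0$. Taking $b\in B_{0,i}$ and using the density of $p_i(\G)$, we get $|f_i(gb)-f_i(g)|\leq2\ell+2$ for all $g\in G_i$. This proves (1).

By Fatou's lemma, \eqref{eq:level} holds for $f$. Let $\varphi$ be the truncation to $[s-2,s+2]$. If $|f(y)-s|\leq1$, then $|d\varphi(f)(y,g)|\geq\min(1,|df(y,g)|)\geq|\psi(df(y,g))|$. So the integral in (3) is at most $8\kappa$.

Finally, let $u\in\B$, so that $du\in L^1\cap L^2$. The left side of \eqref{eq:EL} tends to $\int_E\psi(df)\,du$, by \eqref{eq:small} and dominated convergence. The right side equals $\frac\kappa n\sum_{k=1}^n(Ju(x_k)-Ju(x_{-k}))$. This proves (4).
\end{proof}

\section{Schreier Graphs with More Than One End}\label{sec:ends}

For $H<\G$, put $L_i:=\overline{p_i(H)}$ and $Z_i:=L_i\bs G_i$. The natural map $\Sigma\to Z_i$ has dense image.

\subsection{Subgroups Coming from a Factor}

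\begin{definition}
We say that $H$, or $\Sigma$, is \emph{of type $i$} if $H\cap\G_U$ has finite index in $\G_U$ for some open subgroup $U<G_i$. It is \emph{of no type} if this holds for no $i$.
\end{definition}

These notions are invariant under conjugation and commensurability.

\begin{lemma}\label{lem:type}
If $H$ is of type $i$, then $L_i$ is open and $H$ has finite index in $\G_{L_i}$. Thus $Z_i$ is discrete and $\Sigma\to Z_i$ is onto with finite fibres.
\end{lemma}

\begin{proof}
The closure of $p_i(H\cap\G_U)$ has finite index in $U$, so it is open, and hence so is $L_i$. Since $p_i(H)$ is dense in $L_i$, we have $\G_{L_i}=H\,\G_{U\cap L_i}$. So the orbit $o\G_{L_i}$ lies in the finite set $o\G_U$.
\end{proof}

\begin{lemma}\label{lem:one}
If, in Proposition~\ref{prop:harm}, $f_i$ is the only non-constant summand of $f$, then $H$ is of type $i$.
\end{lemma}

\begin{proof}
The function $w:=e_i\cdot\max(0,1-|f-f(o)|)$ is continuous and integrable on $Y$. It depends only on the $i$-th coordinate, and $c:=w(o)/2>0$. The function $n(g):=\#\{x\in\Sigma:w(xg)>c\}$ on $G$ is lower semicontinuous and left $\G$-invariant, and depends only on $p_i(g)$. By density it is constant. Its integral over $\F$ is the measure of $\{w>c\}$, which is finite.

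So $\Sigma':=\{x\in\Sigma:w(x)>c\}$ is a finite set containing $o$. By continuity, $\Sigma'\g\subset\Sigma'$ whenever $p_i(\g)$ is close enough to $e$. The stabilizer of $\Sigma'$ therefore equals $\G_U$, where $U$ is the closure of its projection to $G_i$, and $U$ is open. Thus $o\G_U$ is finite.
\end{proof}

\begin{prop}\label{prop:type}
Let $H$ be of type $i$. Every cut $A\subset\Sigma$ is commensurate to the preimage of a subset $\bar A\subset Z_i$ whose stabilizer in $G_i$ is open. The set $\bar A$ is infinite, has infinite complement, and is commensurated by $G_i$.
\end{prop}

\begin{proof}
The fibres of $Y\to Z_i$ are permuted transitively by $G$ and preserved by $G_i'$. They have finite positive measure, because $H$ is a lattice in the open subgroup $L_i\times G_i'$. Let $a:=\one_{A\F}$, and let $\bar a$ be obtained by averaging $a$ over each fibre. Averaging commutes with $G$ and contracts the $L^1$-norm, so $\bar a\in\B$.

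Let $f$ be associated with any line. By Lemma~\ref{lem:liouville} applied to a fibre, $f_j$ is constant for $j\neq i$. So $f$ is constant on fibres, and therefore $\int_E\psi(df)\,d(a-\bar a)=0$. By Proposition~\ref{prop:harm}(4), the function $J(a-\bar a)=\one_A-J\bar a$ takes the same value $c$ at all ends. Hence it tends to $c$ at infinity in $\Sigma$.

Now $J\bar a$ is the pull-back of the function $b(z):=\int\bar a(zk)\,d\nu(k)$ on $Z_i$, where $\nu$ is the image in $G_i$ of the normalized Haar measure of $V$. Since $\nu$ is absolutely continuous,
\[
\sup_z|b(zk)-b(z)|\leq\|k\nu-\nu\|\longrightarrow0\qquad\text{as }k\to e .
\]
The values of $b$ accumulate only at $-c$ and $1-c$. Choose $t\in(-c,1-c)$ outside their closure. Then $\bar A:=\{b>t\}$ has open stabilizer, and its preimage is commensurate to $A$. The last assertion follows from Lemma~\ref{lem:type} and the density of $p_i(\G)$.
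\end{proof}

\subsection{Subgroups of No Type}

\begin{prop}\label{prop:notype}
Suppose that $\Sigma$ has more than one end and is of no type. Then:
\begin{enumerate}
\item every $Z_i$ is compact, and some $L_j$ has a non-zero continuous homomorphism to $\R$;
\item $\Sigma$ has linear growth and exactly two ends;
\item for every $i$ and every open subgroup $U<G_i$, each $\G_U$-orbit in $\Sigma$ accumulates at both ends;
\item some finite index subgroup $\G_0<\G$ has an epimorphism $\theta:\G_0\to\Z$ that vanishes on $H\cap\G_0$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose a cut $A$, put $a:=\one_{A\F}$, and let $f$ be associated with a line going from an end of $\Sigma\smallsetminus A$ to an end of $A$. Then $\int_E\psi(df)\,da=\kappa$. After renumbering, $\int_{E_1}\psi(d_1f)\,d_1a\neq0$, so $f_1$ is not constant. By Lemma~\ref{lem:one} we may assume that $f_2$ is not constant either.

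For $\eta\in H$ we have $\sum_i\big(f_i(p_i(\eta)g_i)-f_i(g_i)\big)=0$ for all $(g_i)\in G$, so each summand is constant. By continuity there are continuous homomorphisms $\chi_i:L_i\to\R$ with
\[
f_i(lg)=f_i(g)+\chi_i(l)\qquad(l\in L_i,\ g\in G_i).
\]
Let $\hat L:=\prod_iL_i$. The homomorphism $\chi:=\sum_i\chi_i$ on $\hat L$ vanishes on $H$.

\medskip\noindent
\emph{Step 1: at least two of the $\chi_i$ are non-zero.}
For a Borel set $W\subset Z_2$, view $\one_W$ as a function on $Y$ and put
\[
\sigma(W):=\int_{E_1}\one_W(y)\,\psi(d_1f)\,d_1a .
\]
This is a non-zero finite signed measure on $Z_2$. Since $\psi(d_1f)$ is $G_2$-invariant, translating $W$ by an element of $G_2$ amounts to replacing $a$ by a translate. This changes $a$ by an integrable function, by \eqref{eq:a}. Also $\dv_1(\one_W\psi(d_1f))=\one_WD_1f=0$. So \eqref{eq:green} shows that $\sigma$ is $G_2$-invariant, and hence so is its total variation $|\sigma|$.

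If $\chi_2$ were zero, $f_2$ would descend to $Z_2$, and it would be constant by Lemma~\ref{lem:liouville}. So $\chi_2\neq0$. Since $\chi$ vanishes on $H$ and $p_2(H)$ is dense in $L_2$, some other $\chi_j$ is non-zero as well.

\medskip\noindent
\emph{Step 2: linear growth.}
Let $L:=\ker\chi$. The functions $f$, $e_1$ and $e_2$ descend to $L\bs G$. Let $m$ be the push-forward of the measure of $Y$ to $L\bs G$. It is $G$-invariant. It is finite on compact sets, by Proposition~\ref{prop:harm}(3) and the positivity of $e_1$.

Fix $t\in\hat L$ with $\tau:=\chi(t)>0$. Left multiplication by $t$ on $L\bs G$ commutes with $G$, so it multiplies $m$ by a constant. It preserves $e_1$ and adds $\tau$ to $f$. The integrals of $e_1$ over the sets $\{n\tau\leq f<(n+1)\tau\}$, $n\in\Z$, are bounded and not all zero, so the constant is $1$. Thus $m$ induces an invariant measure on $\Omega:=\chi^{-1}(\tau\Z)\bs G$, for which $\{0\leq f<\tau\}$ is a fundamental domain.

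The functions $\sqrt{e_1}$ and $\sqrt{e_2}$ are positive and lie in $L^2(\Omega)$. They are invariant under $G_1'$ and $G_1$ respectively. Let $\Pi$ be the orthogonal projection onto the $G_1$-invariant vectors. It commutes with $G_1'$, so $\Pi\sqrt{e_1}$ is $G$-invariant. Moreover $\langle\Pi\sqrt{e_1},\sqrt{e_2}\rangle=\langle\sqrt{e_1},\sqrt{e_2}\rangle>0$. Hence $\Omega$ has finite measure.

The sets $xV\subset Y$, $x\in\Sigma$, are disjoint and have measure $|V|$, and $|f-f(x)|\leq C$ on $xV$. So, for all $s\in\R$ and $R\geq0$,
\begin{equation}\label{eq:width}
\begin{aligned}
|\{y\in Y:|f(y)-s|\leq R\}|&\leq C(R+1),\\
\#\{x\in\Sigma:|f(x)-s|\leq R\}&\leq C(R+1).
\end{aligned}
\end{equation}
As $f$ is Lipschitz on $\Sigma$, the graph $\Sigma$ has linear growth.

\medskip\noindent
\emph{Step 3: compactness.}
Let $\bar x$ be the image of $x\in\Sigma$ in $\Omega$. Since $xV$ lies in $\{|f-f(x)|\leq C\}$, the measure of $\bar xV$ is bounded below independently of $x$. If the set of all $\bar x$ were not relatively compact, we could select infinitely many disjoint sets $\bar xV$, contradicting Step~2. So this set is relatively compact, and its image in $Z_i$ is dense. Hence $Z_i$ is compact, which proves (1). In particular $\inf e_1>0$.

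\medskip\noindent
\emph{Step 4: two ends.}
If there is a third end, there is a cut $A'$ containing only finitely many points of the line. By \eqref{eq:width}, $f$ is unbounded on $A'$. We assume that it is unbounded above; the other case follows on replacing $f$ by $-f$. Put $a':=\one_{A'\F}$, fix $R\geq1+\sup_{x\in\Sigma,\,v\in V}|f(xv)-f(x)|$, and let
\[
\varphi_s(t):=\max(0,\min(2R,t-s+R)).
\]
The function $d\varphi_s(f)(\cdot,g)$ is bounded by $2R$ and supported in $\{|f-s|\leq R+C\|g\|\}$. So $\varphi_s(f)\in\B$ by \eqref{eq:width}. Apply Proposition~\ref{prop:harm}(4) to $u=a'\varphi_s(f)$, for which $Ju$ vanishes at both ends of the line:
\[
0=\int_Ea'(y)\,\psi(df)\,d\varphi_s(f)+\int_E\varphi_s(f(yg))\,\psi(df)\,da' .
\]
The second integral tends to $0$ as $s\to+\infty$, by dominated convergence. The first integrand is non-negative. If $s=f(x)$ with $x\in A'$, its integral over $E(xV)$ is at least $\frac12|V|\inf e_1$. This is a contradiction, and (2) follows.

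\medskip\noindent
\emph{Step 5: for every $g\in G$ and every non-empty open set $U\subset G_i$, the function $\g\mapsto f(g\g)$ is unbounded above and below on $\G_U$.}
We may assume that $U$ is relatively compact. It then suffices to prove the statement for $h(y):=\sum_{j\neq i}f_j(p_j(gy))$. By Step~1, $h$ is unbounded above and below on every coset of $G_i'$. Suppose that $h$ is bounded above on $\G_U$; the other case is symmetric. Choose non-empty open sets $U',U''\subset G_i$ with $U'U''^{-1}\subset U$, and put
\[
\hat h(y):=\sup\{h(\g y):\g\in\G,\ p_i(\g y)\in U'\}.
\]
This is a measurable function on $\G\bs G$, and the supremum is over a non-empty set by density. It is finite when $p_i(y)\in U''$, by Proposition~\ref{prop:harm}(1). By density it is then finite everywhere.

Along each coset $yG_i'$, the function $\hat h$ is the supremum of a fixed family of functions annihilated by $D_j$, $j\neq i$. Since $\psi$ is increasing and Lipschitz, $D_j\hat h\leq0$ for $j\neq i$. By Lemma~\ref{lem:liouville}, $\hat h$ is essentially constant on almost every such coset. But on each coset it dominates a continuous function that is unbounded above. This contradiction completes the step.

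Since $f$ is proper and Lipschitz on $\Sigma$, it now follows that $f$ tends to $+\infty$ at one end and to $-\infty$ at the other, and that (3) holds.

\medskip\noindent
\emph{Step 6: the translates of $f$ span a finite dimensional space modulo bounded functions.}
The difference $f(g\g)-f(g)$ depends only on $\g$ and on the image of $g$ in the compact space $\prod_iZ_i$. By Step~5 and compactness, there is a finite symmetric set $T\subset\G$ with the following property. For all $i$, $g\in G$ and $k\in B_{0,i}^2$, there are $t_+,t_-\in T$ with
\[
p_i(t_\pm)\in kB_{0,i}\qquad\text{and}\qquad\pm\big(f(gt_\pm)-f(g)\big)>0 .
\]
Let $R:=\sup_{g\in G,\,t\in T}|f(gt)-f(g)|$. Call a word $t_1\cdots t_n$ in $T$ \emph{admissible at} $x\in\Sigma$ if $|f(xt_1\cdots t_r)-f(x)|\leq R$ for all $r\leq n$.

Every element $b_1\cdots b_n$ of $G_i$, with $b_r\in B_{0,i}$, lies in $p_i(t_1\cdots t_n)B_{0,i}$ for some word admissible at $x$. Indeed, suppose that $b_1\cdots b_r=p_i(t_1\cdots t_r)b$ with $b\in B_{0,i}$. Apply the property of $T$ with $k=bb_{r+1}$, and choose for $t_{r+1}$ the sign that moves the value of $f$ towards $f(x)$.

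By \eqref{eq:width}, the words admissible at $x$ are the paths starting at $x$ in a connected $T$-labelled graph with at most $n_0$ vertices, where $n_0$ is independent of $x$. Let $H_x<\G$ be the group of elements read along the closed ones. It fixes $x$ and is generated by words of length at most $2n_0$ in $T$. So only finitely many groups $H_x$ occur. Every admissible word is the product of an element of $H_x$ and a word of length at most $n_0$ in $T$. Hence there are compact sets $K_i$ with
\begin{equation}\label{eq:cobounded}
G_i=p_i(H_x)K_i\qquad\text{for all }x\in\Sigma\text{ and all }i .
\end{equation}

For $x=H\g$ put $f^x:=f(\g\,\cdot)-f(\g)=\sum_if_i^x\circ p_i$, where $f_i^x(e)=0$. This function is left $H_x$-invariant. As before, $f_i^x(p_i(\eta)g)=f_i^x(g)+\chi_i^x(\eta)$ for $\eta\in H_x$, where $\chi_i^x$ lies in the finite dimensional space $\mathrm{Hom}(H_x,\R)$. Consider a linear combination of functions $f^x$ sharing the same group $H_x$. If the corresponding combinations of the $\chi_i^x$ all vanish, it is bounded, by \eqref{eq:cobounded}. So the classes $[f^x]$ modulo bounded functions span a finite dimensional space $\mathcal V$. The group $\G$ acts linearly on $\mathcal V$ by translation, with $[f^x]\cdot\g=[f^{x\g}]$.

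\medskip\noindent
\emph{Step 7: proof of (4).}
Suppose first that there are infinitely many classes $[f^x]$. An element of the image $\bar\G$ of $\G$ in $\mathrm{GL}(\mathcal V)$ is determined by its effect on a basis consisting of such classes. Since $\Sigma$ has linear growth, $\bar\G$ has polynomial growth. By Gromov's theorem \cite{Gr}, it is virtually nilpotent. The image of $H$ fixes $[f^o]$, so it has infinite index in $\bar\G$. In a finitely generated nilpotent group, every subgroup of infinite index lies in the kernel of an epimorphism onto $\Z$. This gives (4).

Suppose now that there are finitely many classes $[f^x]$. If $H_x=H_{x'}$ and $[f^x]=[f^{x'}]$, then $f_i^x-f_i^{x'}$ is bounded. Hence it is $p_i(H_x)$-invariant, and by \eqref{eq:cobounded} it attains its maximum. At a maximum, the equations $D_if_i^x=D_if_i^{x'}=0$ force it to be constant, because $\psi$ is strictly increasing and $\mu_i$ has full support. So $f^x=f^{x'}$.

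There are therefore only finitely many functions $f^x$, and $\G_0:=\{\g\in\G:f^{o\g}=f^o\}$ is a subgroup of finite index. On $\G_0$ the function $f-f(e)$ is a homomorphism to $\R$ that vanishes on $H$. It is non-zero because $f$ is Lipschitz and unbounded on $\G$. Its image is a non-trivial finitely generated free abelian group, which gives (4).
\end{proof}

\begin{cor}\label{cor:line}
In the situation of Proposition~\ref{prop:notype}, one can choose $\G_0$ normal in $\G$ and $H\cap\G_0$ of finite index in $\ker\theta$. For every cut $A\subset\Sigma$, the function $\g\mapsto|A\triangle A\g|$ is then bounded on $[\G_0,\G_0]$.
\end{cor}

\begin{proof}
Replace $\G_0$ by its normal core and rescale $\theta$. The graph $\Sigma_0:=(H\cap\G_0)\bs\G$ is a finite cover of $\Sigma$. It has more than one end and is of no type, so it has linear growth and exactly two ends. It also covers the two-ended graph $\Sigma_1:=\ker\theta\bs\G$. This covering has finite degree. Otherwise the lifts of a ray would be infinitely many disjoint rays, contradicting linear growth.

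The preimage $A_1\subset\Sigma_0$ of a cut of $\Sigma_1$ is therefore a cut. It is invariant under $[\G_0,\G_0]$, which acts trivially on $\Sigma_1$. As $\Sigma_0$ has two ends, the preimage of $A$ is commensurate to $A_1$ or to its complement.
\end{proof}

Theorem~\ref{thm:ends} follows from Lemma~\ref{lem:type} and Corollary~\ref{cor:line}.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

The following lemma will provide the product decomposition.

\begin{lemma}\label{lem:cross}
Let $U<G_i$ be an open subgroup and $\Lambda<\G_U$ a subgroup of finite index. Let $A$ be a cut of a Schreier graph $\Sigma$ that is either of no type or of some type $j\neq i$. Then every $\Lambda$-orbit in $\Sigma$ meets $A$.
\end{lemma}

\begin{proof}
If $\Sigma$ is of no type, this follows from Proposition~\ref{prop:notype}(3), since $x\G_U$ lies in a bounded neighbourhood of $x\Lambda$.

Let $\Sigma$ be of type $j$, and let $\bar A\subset Z_j$ be as in Proposition~\ref{prop:type}. Since $\Lambda$ is a lattice in $U\times G_i'$, the space $\overline{p_j(\Lambda)}\bs G_j$ carries an invariant probability measure. Let $\mathcal O\subset Z_j$ be the image of $x\Lambda$; it is an orbit of $\overline{p_j(\Lambda)}$. For a random coset $\overline{p_j(\Lambda)}g$, the set $\mathcal Og$ is a non-empty random subset of the countable set $Z_j$ with $G_j$-invariant law. So all points of $Z_j$ belong to it with the same positive probability.

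As $\bar A$ is infinite, Fatou's lemma shows that $\mathcal Og\cap\bar A$ is infinite for some $g$. As $\bar A$ is commensurated by $G_j$, the set $\mathcal O\cap\bar A$ is infinite too. Hence so is $x\Lambda\cap A$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\G$ act on $\fH$ on the right by $\fh\cdot\g:=\g^{-1}\fh$. The orbit of $\fh$ is then the Schreier graph of its stabilizer. For a vertex $v$, the set $\sigma_v$ meets each orbit in a commensurated subset. Only finitely many orbits meet $\bigcup_{s\in S}(\sigma_v\triangle\sigma_{sv})$, and every other orbit is contained in $\sigma_v$ or disjoint from it.

Call $\fh$ \emph{active} if $\sigma_v$ meets its orbit in a cut. This does not depend on $v$, it is preserved by complementation, and there are only finitely many active orbits. Let $\mathfrak N$ be the set of inactive halfspaces. On each orbit in $\mathfrak N$, the trace of $\sigma_v$ is finite or cofinite. So $\G$ has bounded orbits in $X(\mathfrak N)$, and it fixes a vertex there by (C2).

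The preimage $X'\subset X$ of this vertex is an intersection of halfspaces, and hence a non-empty invariant convex subcomplex. No inactive halfspace separates two of its points. Every active halfspace does, since each $\G$-orbit of vertices meets both of its sides. The halfspaces of $X'$ are therefore the active halfspaces.

For $i\geq1$ let $\fK_i$ be the set of active halfspaces whose stabilizer is of type $i$. Let $\fK_0$ be the set of those whose stabilizer is of no type. Take $\fh\in\fK_i$ and $\fk\in\fK_j$ with $i\geq1$ and $j\neq i$, and a vertex $v\in X'\cap\fh$. The stabilizer of $\fh$ contains a finite index subgroup $\Lambda$ of some $\G_U$, with $U<G_i$ open. By Lemma~\ref{lem:cross}, there is $\g\in\Lambda$ with $\g^{-1}\fk\in\sigma_v$. Then $\g v\in X'\cap\fh\cap\fk$. The same applies to the complements of $\fh$ and $\fk$. So $\fh$ and $\fk$ are transverse in $X'$, and in particular the sets $\fK_i$ are disjoint. By (C1), we have an equivariant decomposition
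\[
X'=X_0\times\dots\times X_\ell,\qquad X_i:=X(\fK_i).
\]

Let $i\geq1$, and apply Proposition~\ref{prop:type} to the finitely many orbits in $\fK_i$. We find an open subgroup $U<G_i$ such that $\G_U$ has bounded orbits in $X_i$, and hence fixes a vertex. Let $M_i$ be the set of vertices of $X_i$ that are fixed by $\G_U$ for some open subgroup $U<G_i$. It is a non-empty $\G$-invariant median subalgebra. If $\G_U$ fixes $w\in M_i$ and $g\in G_i$, set $gw:=\g w$ for any $\g\in\G$ with $p_i(\g)\in gU$. By density this is well defined. It is an isometric action of $G_i$ with open stabilizers that extends the action of $\G$.

Finally, apply Corollary~\ref{cor:line} to the finitely many orbits in $\fK_0$. We find a normal subgroup $\G_0$ of finite index in $\G$ such that $N:=[\G_0,\G_0]$ has bounded orbits in $X_0$. The set $M_0$ of vertices fixed by $N$ is a non-empty $\G$-invariant median subalgebra, and $\G/N$ is virtually abelian.
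\end{proof}

\begin{example}\label{ex}
The theorem fails without finite generation. Let $Q$ be a non-abelian finite simple group. The group $\G=\bigoplus_{n\in\Z}Q$ embeds diagonally as a cocompact irreducible lattice in $G_1\times G_2$, where
\[
G_1=\bigoplus_{n<0}Q\times\prod_{n\geq0}Q,\qquad G_2=\prod_{n<0}Q\times\bigoplus_{n\geq0}Q .
\]
It acts without inversions and with finite vertex stabilizers on the tree of cosets of the subgroups $\bigoplus_{|n|\leq k}Q$. A subtree is not a non-trivial product. No vertex is fixed by one of the infinite groups $\G_U$, or by the kernel of a homomorphism to a virtually abelian group.
\end{example}

\section{Applications}\label{sec:appl}

\subsection{A Criterion for Property FW}

\begin{proof}[Proof of Corollary~\ref{cor:FW}]
Suppose that some Schreier graph of $\G$ has a cut. If it is of type $i$, Proposition~\ref{prop:type} shows that $G_i$ fails Property FW. If it is of no type, a finite index subgroup of $\G$ maps onto $\Z$, by Proposition~\ref{prop:notype}(4).

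Conversely, in a continuous action of $G_i$ on a CAT(0) cube complex, $\G$ and $G_i$ have the same orbits of vertices. So if $G_i$ fails Property FW, then so does $\G$. If a finite index subgroup of $\G$ maps onto $\Z$, the Schreier graph of the kernel has two ends.
\end{proof}

\subsection{Lattices in Semisimple Lie Groups}

\begin{proof}[Proof of Corollary~\ref{cor:Lie}]
If the Lie group has only one simple factor, the lattice has Property (T), and hence Property FW \cite{NiR}. Otherwise, let $\bar G$ be the adjoint group. The image $\bar\G$ of the lattice is an irreducible lattice in $\bar G$ \cite[Chapter~V]{Ra}. It is finitely generated and square-integrable \cite[\S2]{Sh}, hence integrable for some fundamental domain $\bar\F$.

Let $G=G_1\times\dots\times G_\ell$ be the universal cover of $\bar G$, written as the product of its simple factors, and let $\G<G$ be the preimage of $\bar\G$. This is a finitely generated irreducible lattice. The original lattice is a quotient of a finite index subgroup of $\G$, so it suffices to treat $\G$.

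We first check that $\G$ is integrable. There is a Borel section $\varsigma:\bar G\to G$ whose defect $\varsigma(g)\varsigma(g')\varsigma(gg')^{-1}$ takes only finitely many central values; this holds for every connected Lie group with linear radical \cite[Theorem~1.1]{CMPS}. In particular $|\varsigma(\g)|\leq C(|\g|+1)$ for $\g\in\bar\G$. Take $\F:=\varsigma(\bar\F)$. For $g\in G$ with image $\bar g$, the element $\alpha(\varsigma(\omega),g)$ differs from $\varsigma(\bar\alpha(\omega,\bar g))$ by a central element in a finite set that depends only on $g$. So $\G$ is integrable.

The groups $G_i$ are connected, so every subgroup of infinite index in $\G$ is of no type. Suppose that some Schreier graph of $\G$ has more than one end. Then Proposition~\ref{prop:notype}(4) gives a finite index subgroup $\G_0$ and an epimorphism $\theta:\G_0\to\Z$. The Schreier graph of $H=\ker\theta$ has two ends. By Proposition~\ref{prop:notype}(1), some $L_j=\overline{p_j(H)}$ is cocompact in $G_j$ and has a non-zero continuous homomorphism to $\R$.

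Now $L_j$ is normalized by $p_j(\G_0)$, which is dense in the connected group $G_j$. So $L_j$ is a closed normal subgroup, and it is either central or all of $G_j$. The centre is not cocompact, and $G_j$ has no non-zero homomorphism to $\R$. This contradiction completes the proof.
\end{proof}

\begin{thebibliography}{CMPS}

\bibitem[BM]{BM} M.~Burger and N.~Monod, \emph{Continuous bounded cohomology and applications to rigidity theory}, Geom. Funct. Anal. \textbf{12} (2002), 219--280.

\bibitem[CS]{CS} P.-E.~Caprace and M.~Sageev, \emph{Rank rigidity for CAT(0) cube complexes}, Geom. Funct. Anal. \textbf{21} (2011), 851--891.

\bibitem[CD]{CD} I.~Chatterji and C.~Dru\c{t}u, \emph{Median geometry for spaces with measured walls and for groups}, arXiv:1708.00254.

\bibitem[CFI]{CFI} I.~Chatterji, T.~Fern\'os and A.~Iozzi, \emph{The median class and superrigidity of actions on CAT(0) cube complexes}, with an appendix by P.-E.~Caprace, J. Topol. \textbf{9} (2016), 349--400.

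\bibitem[CM]{CM} I.~Chatterji and L.~Messaci, \emph{Median spaces with the strict separation property and superrigidity of actions}, arXiv:2610.27866.

\bibitem[CMPS]{CMPS} I.~Chatterji, G.~Mislin, C.~Pittet and L.~Saloff-Coste, \emph{A geometric criterion for the boundedness of characteristic classes}, Math. Ann. \textbf{351} (2011), 541--569.

\bibitem[Co1]{Co1} Y.~Cornulier, \emph{Group actions with commensurated subsets, wallings and cubings}, arXiv:1302.5982.

\bibitem[Co2]{Co2} Y.~Cornulier, \emph{Irreducible lattices, invariant means, and commensurating actions}, Math. Z. \textbf{279} (2015), 1--26.

\bibitem[DG]{DG} T.~Delzant and M.~Gromov, \emph{Cuts in K\"ahler groups}, Progr. Math. \textbf{248}, Birkh\"auser, 2005, 31--55.

\bibitem[Fi]{Fi} E.~Fioravanti, \emph{Superrigidity of actions on finite rank median spaces}, Adv. Math. \textbf{352} (2019), 1206--1252.

\bibitem[Ge]{Ge} V.~Gerasimov, \emph{Fixed-point-free actions on cubings}, Siberian Adv. Math. \textbf{8} (1998), 36--58.

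\bibitem[Gr]{Gr} M.~Gromov, \emph{Groups of polynomial growth and expanding maps}, Publ. Math. IH\'ES \textbf{53} (1981), 53--73.

\bibitem[LT]{LT} P.~Li and L.-F.~Tam, \emph{Harmonic functions and the structure of complete manifolds}, J. Differential Geom. \textbf{35} (1992), 359--383.

\bibitem[MM]{MM} B.~Ma and L.~Messaci, \emph{Cocycle superrigidity for median spaces of finite rank}, arXiv:2506.19043.

\bibitem[Mo]{Mo} N.~Monod, \emph{Superrigidity for irreducible lattices and geometric splitting}, J. Amer. Math. Soc. \textbf{19} (2006), 781--814.

\bibitem[NR]{NR} T.~Napier and M.~Ramachandran, \emph{Structure theorems for complete K\"ahler manifolds and applications to Lefschetz type theorems}, Geom. Funct. Anal. \textbf{5} (1995), 809--851.

\bibitem[NiR]{NiR} G.~Niblo and M.~Roller, \emph{Groups acting on cubes and Kazhdan's property (T)}, Proc. Amer. Math. Soc. \textbf{126} (1998), 693--699.

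\bibitem[Ra]{Ra} M.~S.~Raghunathan, \emph{Discrete subgroups of Lie groups}, Springer, 1972.

\bibitem[Ro]{Ro} M.~Roller, \emph{Poc sets, median algebras and group actions}, Habilitationsschrift, Regensburg, 1998.

\bibitem[Sh]{Sh} Y.~Shalom, \emph{Rigidity of commensurators and irreducible lattices}, Invent. Math. \textbf{141} (2000), 1--54.

\bibitem[Zh]{Zh} S.~Zhao, \emph{On cube and Cremona rigidity for higher-rank lattices}, arXiv:2607.07940.

\end{thebibliography}

\end{document}
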